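\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\A{{\mathcal A}}\def\B{{\mathcal B}}\def\PP{{\mathcal P}}
\def\E{{\mathbb E}}\def\T{{\mathbb T}}\def\Z{{\mathbb Z}}
\def\bp{{\mathbf p}}\def\bm{{\mathbf m}}
\def\grm{{\mathfrak m}}\def\grM{{\mathfrak M}}
\def\grS{{\mathfrak S}}\def\grJ{{\mathfrak J}}
\def\eps{\varepsilon}\def\le{\leqslant}\def\ge{\geqslant}
\def\d{\,{\rm d}}
\DeclareMathOperator{\mes}{mes}

\begin{document}
\title[Waring's problem]{Waring's problem for intermediate powers: large values on many fibres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We derive a new iteration for the moments of smooth Weyl sums by counting their large values on the fibres of many power maps at once. It improves the known bound for $G(k)$ when $6\le k\le 16$, giving for example $G(6)\le 22$, $G(7)\le 27$ and $G(9)\le 37$. It also shows that every integral diagonal form of degree $9$ in $37$ variables has a non-trivial integral zero, and here $37$ is best possible.
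\end{abstract}
\maketitle

\section{Introduction}
Fix $k\ge 3$, and write $R_s(N)$ for the number of solutions of $x_1^k+\dots+x_s^k=N$ in positive integers. Hardy and Littlewood \cite{HL} showed that when $s$ is large enough, one has
\begin{equation}\label{1.1}
R_s(N)\sim\frac{\Gamma(1+1/k)^s}{\Gamma(s/k)}\grS_s(N)N^{s/k-1},
\end{equation}
where $\grS_s(N)$ is the singular series. Vaughan and Wooley \cite{VW18} refined this formula to an expansion with several terms. Their major arc analysis needs only $O(k)$ variables for each term, but the minor arcs at present require about $k^2$ variables even for (\ref{1.1}) (see \cite{Bou17}). If one is content with a lower bound for $R_s(N)$, then the variables may be restricted to smooth numbers, and far fewer suffice. The central quantity is then $G(k)$, the least $s$ such that every large integer is a sum of at most $s$ positive $k$th powers.

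The iterative method of Vaughan \cite{Vau89} and the efficient differencing of Wooley \cite{Woo92} led to the bounds $G(6)\le 24$ in \cite{VW94}, $G(7)\le 31$ in \cite{Woo16}, and $G(k)\le\lceil k(\log k+4.20032)\rceil$ in \cite{BW}. Chow and Dietmann \cite{CD} have recently proved that $G(k)\ll k$. Developing their method, Davidson \cite{Dav1,Dav2} obtained $G(k)<6.873k$, together with the earlier bounds for $k\ge 8$ recorded below. We define $H(k)$ by the last row of the table.
\[
\begin{array}{c|ccccccccccc}
k&6&7&8&9&10&11&12&13&14&15&16\\ \hline
\text{earlier bound}&24&31&38&44&50&57&64&70&77&83&90\\
H(k)&22&27&32&37&43&49&54&59&64&69&75
\end{array}
\]

\begin{theorem}\label{t1}
Let $6\le k\le 16$ and $s\ge H(k)$. Then there is a number $A$ such that $R_s(N)\gg N^{s/k-1}(\log N)^{-A}$ for all large $N$. In particular, one has $G(k)\le H(k)$.
\end{theorem}

When $k=8$, this meets the classical lower bound $G(8)\ge 32$. Half as many summands suffice for almost all integers.

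\begin{theorem}\label{t2}
Let $6\le k\le 15$, $k\ne 8$ and $s\ge\frac12H(k)$. Then for some $\nu>0$, all but $O(N^{1-\nu})$ of the positive integers up to $N$ are sums of $s$ positive $k$th powers.
\end{theorem}

For diagonal forms of degree $9$, we reach the limit set by congruence conditions.

\begin{theorem}\label{t3}
For any integers $c_1,\dots,c_{37}$, the equation $c_1x_1^9+\dots+c_{37}x_{37}^9=0$ has a solution in integers not all zero. The corresponding assertion for $36$ variables is false.
\end{theorem}

These conclusions follow from a mean value estimate. Let $R$ be large, let $\PP$ be the set of primes in $(R/2,R]$, and put $L=\#\PP$. With $\T={\mathbb R}/\Z$ and $e(z)=e^{2\pi iz}$, define
\[
f_n(\alpha)=L^{-n}\sum_{p_1,\dots,p_n\in\PP}e\bigl(\alpha(p_1\cdots p_n)^k\bigr)
\quad\text{and}\quad U_s(n)=\int_\T|f_n(\alpha)|^s\d\alpha .
\]
We say that $\Delta\ge0$ is \emph{admissible} for the real number $s$ when, for each $\eta>0$, there is a number $C$ independent of $n$ such that
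\begin{equation}\label{1.2}
U_s(n)\ll R^{C-n(k-\Delta-\eta)}
\end{equation}
for every fixed $n\ge 0$.

\begin{theorem}\label{t4}
Let $j\ge1$ and $k\ge 2j+4$ be integers, and suppose that $\Delta$ is admissible for some $s\ge k+2$. Put
\begin{equation}\label{1.3}
D=\max\{2\Delta,\Delta+1\}\quad\text{and}\quad
\tau=\frac{(j+2)D}{2k+(2^{j+2}-2)D},
\end{equation}
and suppose that $\tau\le 2^{-j-1}$. Then whenever $0<t\le 2$, the exponent $\max\{0,\Delta-\frac12t\tau\}$ is admissible for $s+t$.
\end{theorem}

Our starting point is the method of Chow and Dietmann \cite{CD}. They use a Gram matrix, in the manner of Hal\'asz and Montgomery \cite{Mon}, to count the large values of a Weyl sum on one fibre of the map $\alpha\mapsto m^k\alpha$. Davidson \cite{Dav1} turns this count into a recursion for moments, and the case $D=2\Delta$ of Theorem \ref{t4} is essentially his. The saving in that recursion tends to zero with $\Delta$, as it does in efficient differencing.

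The new case is $D=\Delta+1$, in which the saving stays bounded away from zero. We apply the Gram matrix to the union, over all $m$ of a given size, of the fibres through one point. The denominators are thereby squared, but the large values must now be shared among all of these fibres. One difficulty is that fibres belonging to different $m$ overlap heavily. We overcome it by showing that a small moment of the fibre size is almost log-convex in the number of prime factors of $m$.

The gain is confined to $\Delta<1$, and so it does not improve the known bound for $\limsup G(k)/k$. Nor do we reach the bound $2k+1$ conjectured by Hardy and Littlewood for $k$ not a power of $2$, or establish (\ref{1.1}) in any new range.

The argument is arranged as follows. In \S2 we estimate the exponential sums that occur in the Gram matrix, and in \S3 we use them to count large values. The convexity argument occupies \S4. We prove Theorem \ref{t4} in \S5 and carry out the iteration in \S6. The circle method is applied in \S\S7 and 8, where we obtain Theorems \ref{t1} and \ref{t3}, and Theorem \ref{t2} follows in \S9.

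Throughout, the integer $n$ is fixed, $R$ is large in terms of all fixed parameters, and $P=R^n$. Implicit constants may depend on any fixed parameter, including $n$ and the arbitrary positive number $\eps$. Thus $R^n\ll R^\eps L^n$. When $\bp\in\PP^l$, we write
\[
m_\bp=p_1\cdots p_l\quad\text{and}\quad K_\bp=\{b\in\T:m_\bp^kb=0\},
\]
and $\E_\bp$ denotes the average over $\PP^l$. Then for $0\le l\le n$ one has
\begin{equation}\label{1.4}
f_n(\alpha)=\E_\bp f_{n-l}(m_\bp^k\alpha).
\end{equation}
Finally, we write $\omega(x)$ for the number of $\bp\in\PP^n$ with $m_\bp=x$, so that $\omega(x)\le n!$.

\section{An auxiliary exponential sum}
Let $Q$ be a natural number composed of at most $n$ distinct primes from $\PP$, and let $\Psi\in\Z[x]$. We say that $(Q,\Psi)$ has \emph{type} $d$ when, for each $p\mid Q$, the polynomial $\Psi$ reduces modulo $p$ to a non-zero constant multiple of $x^d$.

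\begin{lemma}\label{l21}
Suppose that $(Q,\Psi)$ has type $d$, where $2\le d\le k$. Then uniformly in $b\in\Z$, one has
\[
\sum_{\substack{x=1\\(x,Q)=1}}^Qe\bigl((\Psi(x)+bx)/Q\bigr)\ll Q^{1/2}.
\]
\end{lemma}

\begin{proof}
By the Chinese remainder theorem we may suppose that $Q=p^r$. When $r=1$, we apply Weil's bound. When $r\ge2$, put $u=\lfloor r/2\rfloor$. Translating $x$ by multiples of $p^{r-u}$, we see that only those $x$ with $\Psi'(x)+b\equiv0\pmod{p^u}$ contribute. Since $p\nmid\Psi''(x)$ when $p\nmid x$, Hensel's lemma confines these $x$ to at most $d-1$ classes modulo $p^u$. If $r$ is even, each class has $p^{r/2}$ elements. If $r$ is odd, each class contributes $p^u$ times a quadratic Gauss sum of modulus $p^{1/2}$.
\end{proof}

We next apply the $q$-analogue of van der Corput's method, which goes back to Heath-Brown \cite{HB}. A closely related estimate appears in \cite[\S3]{Dav1}. Write
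\[
r_j(\tau)=j+2-(2^{j+2}-2)\tau .
\]

\begin{lemma}\label{l22}
Let $j\ge0$ and $0<\tau\le2^{-j-1}$. Suppose that $(Q,\Psi)$ has type $d$, where $j+2\le d\le k$, and that $Q\le P^{r_j(\tau)}$. Let $w$ be a product of at most $n/2$ distinct primes from $\PP$, including all those dividing $Q$. Then for each interval $I$ of length $|I|\le P$, one has
\[
\sum_{\substack{x\in I\\(x,w)=1}}e(\Psi(x)/Q)=|I|{\mathcal M}+O(RP^{1-\tau}),
\]
where ${\mathcal M}$ is the mean of $1_{(x,w)=1}e(\Psi(x)/Q)$ over a period. Moreover, one has ${\mathcal M}\ll Q^{-1/2}$.
\end{lemma}

\begin{proof}
The bound for ${\mathcal M}$ follows from Lemma \ref{l21}. We remove the primes dividing $w$ but not $Q$ by M\"obius inversion. This produces $O(1)$ sums of the same type over intervals no longer than $I$, so we may suppose that $w\mid Q$. If $Q\le P^{2-2\tau}$, then completion of the sum and Lemma \ref{l21} give the error term $O(Q^{1/2}\log 2Q)$, which suffices. This covers the case $j=0$.

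Now let $j\ge1$ and $Q>P^{2-2\tau}$, and proceed by induction on $j$. Here $|I|{\mathcal M}\ll P^\tau$, so we need only bound the sum $S$ in question. Since $w\le P^{1/2}\le P^{1-2\tau}$, we may choose $B$ with
\[
w\mid B,\quad B\mid Q\quad\text{and}\quad P^{1-2\tau}\le B\le RP^{1-2\tau}.
\]
Then $Q_1=Q/B$ satisfies $P/R\le Q_1\le P^{r_{j-1}(2\tau)}$. Sorting $x$ into classes modulo $B$ and applying Cauchy's inequality, we obtain
\[
|S|^2\ll BP+B\sum_{1\le h\le P/B}\Bigl|\sum_{\substack{x,\,x+Bh\in I\\(x,w)=1}}e\bigl(h\Psi_h(x)/Q_1\bigr)\Bigr|,
\]
where $\Psi_h(x)=(\Psi(x+Bh)-\Psi(x))/(Bh)$. This polynomial is congruent to $\Psi'$ modulo $w$. After reducing $h/Q_1$ to lowest terms, we therefore have a pair of type $d-1$ with modulus $Q_1/(Q_1,h)$. By the inductive hypothesis, the inner sum is
\[
\ll P(Q_1,h)^{1/2}Q_1^{-1/2}+RP^{1-2\tau}.
\]
As $Q_1$ has $O(1)$ divisors and $\tau\le\frac14$, it follows that
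\[
|S|^2\ll RP^{2-2\tau}+P^2Q_1^{-1/2}\ll RP^{2-2\tau}.
\]
This completes the inductive step.
\end{proof}

\section{Large values on a union of fibres}
We first set aside those points at which $f_n$ is controlled by a shorter sum or by a translate. Call $\beta\in\T$ \emph{regular} when
\begin{equation}\label{3.1}
\bigl|f_{n-u}\bigl(m_\bp^k(\beta-a/q)\bigr)\bigr|\le R^{i/2}L^u(\log R)^{-1}|f_n(\beta)|
\end{equation}
whenever $0\le i,u\le n$, $i+u\ge1$, $\bp\in\PP^u$, $a\in\Z$, and $q$ is a product of $i$ distinct primes from $\PP$. Let ${\mathcal R}$ be the set of regular points.

\begin{lemma}\label{l31}
When $v\ge k+2$, one has
\[
U_v(n)\ll\int_{\mathcal R}|f_n(\beta)|^v\d\beta+\sum_{u=1}^nR^{-ku}U_v(n-u).
\]
\end{lemma}

\begin{proof}
Outside ${\mathcal R}$, one of the inequalities (\ref{3.1}) fails. For given $i$ and $u$, there are at most $R^{2i}L^u$ choices for $a/q\in\T$ and $\bp$. Translations and non-zero integral dilations preserve measure on $\T$, and so
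\[
\int_{\T\setminus{\mathcal R}}|f_n(\beta)|^v\d\beta\le(\log R)^v\sum_{\substack{0\le i,u\le n\\ i+u\ge1}}R^{i(2-v/2)}L^{u(1-v)}U_v(n-u).
\]
Since $v>4$, the terms with $u=0$ contribute at most $\frac12U_v(n)$. Since $v-1>k$, each remaining term is $O(R^{-ku}U_v(n-u))$.
\end{proof}

\begin{lemma}\label{l32}
Let $0\le j\le k-2$ and $0<\tau\le2^{-j-1}$, and let $h$ be a natural number with $h\le n/2$ and $kh\le nr_j(\tau)$. Suppose that any two elements of the finite set $\B\subset\T$, distinct or not, lie in a common group $K_\bp$ with $\bp\in\PP^h$. Suppose also that $\delta\ge RP^{-\tau/2}$. Then uniformly in $\alpha\in\T$, one has
\[
\#\{b\in\B:\alpha+b\in{\mathcal R}\text{ and }|f_n(\alpha+b)|\ge\delta\}\ll R^\eps\delta^{-2}.
\]
\end{lemma}

\begin{proof}
We may suppose that all elements of $\B$ are counted, and we put $Z=\#\B$. Each $b\in\B$ is uniquely a sum $\sum_{p\in S(b)}b_p$, in which $S(b)\subset\PP$ and $b_p$ is non-zero with order a power of $p$. Let $\mu(b_p)$ be the mean of $e(b_px^k)$ over the integers $x$ prime to $p$. Then $\mu(b_p)\ll R^{-1/2}$ when $b_p$ has order $p$. Otherwise $\mu(b_p)=0$, because $p\nmid k$. We test against the functions
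\[
\phi_b(x)=\prod_{p\in S(b)}1_{p\nmid x}\bigl(e(b_px^k)-\mu(b_p)\bigr).
\]

Let $G(b,b')$ be the mean of $\phi_b\overline{\phi_{b'}}$ over a period. Each factor of $\phi_b$ has mean zero, so by the Chinese remainder theorem $G(b,b')=0$ unless $S(b)=S(b')$. The block of $G$ belonging to a given set $S$ is a principal submatrix of a tensor product of Gram matrices, one for each $p\in S$. Each of these has operator norm at most $k$. Indeed, subtracting the mean does not increase the $L^2$ norm on the units modulo $p^r$, the map $x\mapsto x^k$ is at most $k$-to-one on these units, and additive characters are orthonormal. Hence $G$ has operator norm at most $k^h$.

Next, the function $\phi_b\overline{\phi_{b'}}$ is a linear combination, with bounded coefficients, of $O(1)$ functions $1_{(x,w)=1}e(ax^k/Q)$. Here $w$ is the product of the primes in $S(b)\cup S(b')$, one has $(a,Q)=1$, and $Q\le R^{kh}\le P^{r_j(\tau)}$. Lemma \ref{l22} therefore gives
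\[
\sum_{1\le x\le P}\phi_b(x)\overline{\phi_{b'}(x)}=PG(b,b')+O(RP^{1-\tau}).
\]
The matrix with these entries has operator norm $O(P+ZRP^{1-\tau})$. Put
\[
T_b=L^{-n}\sum_{1\le x\le P}\omega(x)e(\alpha x^k)\phi_b(x).
\]
Since $\sum_x\omega(x)^2\ll L^n$, we deduce that
\begin{equation}\label{3.2}
\sum_{b\in\B}|T_b|^2\ll R^\eps(1+ZRP^{-\tau})\le R^\eps(1+Z\delta^2/R).
\end{equation}

It remains to compare $T_b$ with $f_n(\beta)$, where $\beta=\alpha+b$. When $S\subset S(b)$, write $b_S=\sum_{p\in S}b_p$ and $\mu_S=\prod_{p\in S}(-\mu(b_p))$. We expand $\phi_b$, and detect the conditions $p_1,\dots,p_n\notin S(b)$ by inclusion and exclusion. Thus
\[
T_b=\sum_{S\subset S(b)}\mu_S\sum_{u=0}^n(-1)^u\binom nuL^{-u}\sum_{\bp\in S(b)^u}f_{n-u}\bigl(m_\bp^k(\beta-b_S)\bigr).
\]
The term with $S=\emptyset$ and $u=0$ is $f_n(\beta)$. Also $\mu_S\ll R^{-\#S/2}$, and $\mu_S=0$ unless $b_S$ has squarefree denominator. By (\ref{3.1}), the other terms contribute $O(|f_n(\beta)|/\log R)$. Hence $|T_b|\ge\delta/2$, and the lemma follows from (\ref{3.2}).
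\end{proof}

\section{The size of a typical fibre}
Let $\A\subset\T$ have positive measure, and let $1\le l\le n$. We suppose in this section that
\begin{equation}\label{4.1}
\#\Bigl(\A\cap\bigcup_{\bp\in\PP^l}(\alpha+K_\bp)\Bigr)\le Z\qquad(\alpha\in\T).
\end{equation}
For a tuple $\bp$ of any length, write $N_\bp(\alpha)=\#(\A\cap(\alpha+K_\bp))$. If the fibres in (\ref{4.1}) met only at $\alpha$, then $N_\bp(\alpha)$ would have mean at most $1+ZL^{-l}$. We show that, despite the overlaps, a bound of this strength holds for a small moment. Put $\gamma=1/(k+1)$ and
\[
\Theta_i=\frac1{\mes\A}\,\E_{\bp\in\PP^i}\int_\A N_\bp(\alpha)^\gamma\d\alpha ,
\]
so that $1=\Theta_0\le\Theta_1\le\cdots$.

\begin{lemma}\label{l41}
For $i\ge1$, one has $\Theta_i^2\le2\Theta_{i-1}\Theta_{i+1}$.
\end{lemma}

\begin{proof}
By Cauchy's inequality,
\begin{equation}\label{4.2}
\Theta_i^2\le\frac{\Theta_{i-1}}{\mes\A}\,\E_{\bp\in\PP^{i-1}}\E_{q,q'\in\PP}\int_\A\Bigl(\frac{N_{\bp,q}N_{\bp,q'}}{N_\bp}\Bigr)^\gamma\d\alpha .
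\end{equation}
An integral over $\A$ is unchanged when the integrand is replaced by its average over $\A\cap(\alpha+K)$, for any finite subgroup $K$ of $\T$.

Suppose first that $q\ne q'$, and consider a coset of $K_{\bp,q,q'}$ containing $M\ge1$ points of $\A$. The cosets of $K_\bp$ within it are the cells of a $q^k\times q'^k$ grid, whose rows and columns are the cosets of $K_{\bp,q}$ and $K_{\bp,q'}$. The sum of $N_{\bp,q}N_{\bp,q'}/N_\bp$ over the $M$ points equals the sum, over the occupied cells, of the row total times the column total. This is at most $M^2$. By concavity, the integrand in (\ref{4.2}) has average at most $M^\gamma=N_{\bp,q,q'}^\gamma$ on these points.

When $q=q'$, we consider instead a coset of $K_{\bp,q}$ containing $M$ points of $\A$. It has $q^k$ cells, so the corresponding sum is at most $R^kM^2$, and the average of the integrand is at most $R^{k\gamma}N_{\bp,q}^\gamma$. Altogether, we have
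\[
\Theta_i^2\le\Theta_{i-1}\bigl(\Theta_{i+1}+L^{-1}R^{k\gamma}\Theta_i\bigr).
\]
The lemma follows, since $R^{k\gamma}\le L$ and $\Theta_i\le\Theta_{i+1}$.
\end{proof}

\begin{lemma}\label{l42}
One has $\Theta_l\ll(1+ZL^{-l})^\gamma$.
\end{lemma}

\begin{proof}
For $\bp\in\PP^l$, let $\bp(i)$ denote $\bp$ with its $i$th entry deleted. Let $N_\bp^*(\alpha)$ count those $b\in K_\bp$ with $\alpha+b\in\A$ that lie in no group $K_{\bp(i)}$. For such $b$, the number $m_\bp$ is the least natural number $m$ with $m^kb=0$. Thus $b$ is counted for at most $l!$ tuples $\bp$, and (\ref{4.1}) gives $\E_\bp N_\bp^*(\alpha)\le l!ZL^{-l}$. Since $N_\bp\le N_\bp^*+\sum_iN_{\bp(i)}$ and $\gamma<1$, we find that
\[
\Theta_l\le(l!ZL^{-l})^\gamma+l\Theta_{l-1}.
\]
This proves the lemma when $\Theta_l\ge2l\Theta_{l-1}$. Otherwise, Lemma \ref{l41} shows that $\Theta_i/\Theta_{i-1}\le2^{l-i}\Theta_l/\Theta_{l-1}\ll1$ for $1\le i\le l$, whence $\Theta_l\ll1$.
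\end{proof}

\begin{lemma}\label{l43}
Suppose, in addition to (\ref{4.1}), that $|f_n|\ge\delta$ on $\A$. Then for $v\ge k+2$, one has
\[
\delta^v\mes\A\ll(1+ZL^{-l})R^{-kl}U_v(n-l).
\]
\end{lemma}

\begin{proof}
When $\alpha\in\A$, it follows from (\ref{1.4}) and H\"older's inequality that
\[
\delta^v\le\bigl(\E_\bp N_\bp(\alpha)^{1/(v-1)}\bigr)^{v-1}\,\E_\bp\frac{|f_{n-l}(m_\bp^k\alpha)|^v}{N_\bp(\alpha)}.
\]
As $1/(v-1)\le\gamma$, the first factor is at most $(\E_\bp N_\bp(\alpha)^\gamma)^{1/\gamma}$. By Lemma \ref{l42}, this is $O(1+ZL^{-l})$ on a subset of $\A$ of measure at least $\frac12\mes\A$. We integrate over this subset, and note that averaging over cosets of $K_\bp$ gives
\[
\int_\A\frac{|f_{n-l}(m_\bp^k\alpha)|^v}{N_\bp(\alpha)}\d\alpha\le m_\bp^{-k}U_v(n-l).
\]
The lemma follows, since $m_\bp\gg R^l$.
\end{proof}

\section{Combining the estimates}
We can now prove Theorem \ref{t4}. Put $v=s+t$ and $\Delta'=\max\{0,\Delta-\frac12t\tau\}$. Fix $\eta>0$, let $C$ be as in (\ref{1.2}), and put $C'=\max\{kD/\tau,C+D+2\}$. We show by induction on $n$ that
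\begin{equation}\label{5.1}
U_v(n)\ll R^{C'-n(k-\Delta'-\eta)}.
\end{equation}
When $n<D/\tau$, this follows from the bound $U_v(n)\le1$. Otherwise, put $l=\lfloor n\tau/D\rfloor\ge1$. The definition (\ref{1.3}) is equivalent to the relation $2k\tau/D=r_j(\tau)$. Hence
\[
2kl\le nr_j(\tau)\le n(j+2)\le kn/2,
\]
and Lemma \ref{l32} is applicable with $h=2l$.

Call a quantity \emph{acceptable} when it is bounded by a constant multiple of the right hand side of (\ref{5.1}). By the inductive hypothesis, the quantities
\begin{equation}\label{5.2}
R^{\eps-ku}U_v(n-u)\qquad(1\le u\le n)
\end{equation}
are acceptable when $\eps\le\eta$. In view of Lemma \ref{l31}, it therefore suffices to integrate over ${\mathcal R}$. The points with $|f_n|<RP^{-\tau/2}$ contribute at most $R^2P^{-t\tau/2}U_s(n)$, which is acceptable by (\ref{1.2}). The remaining points lie in $O(\log R)$ sets
\[
\A=\{\alpha\in{\mathcal R}:\delta\le|f_n(\alpha)|<2\delta\}\qquad(RP^{-\tau/2}\le\delta\le1),
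\]
each of which contributes $O(\delta^v\mes\A)$.

Suppose first that $\Delta<1$, so that $D=\Delta+1$. We apply Lemma \ref{l32} with $\B$ the union of the groups $K_\bp$ for $\bp\in\PP^l$. This gives (\ref{4.1}) with $Z\ll R^\eps\delta^{-2}$. If $\delta^{-2}\le R^l$, then Lemma \ref{l43} bounds $\delta^v\mes\A$ by a quantity of the form (\ref{5.2}). If not, we apply that lemma with $s$ in place of $v$, and obtain
\[
\delta^s\mes\A\ll\delta^{-2}R^{\eps-(k+1)l}U_s(n-l).
\]

Suppose next that $\Delta\ge1$, so that $D=2\Delta$. We apply Lemma \ref{l32} to each group $K_\bp$ with $\bp\in\PP^{2l}$, and find that $N_\bp(\alpha)\ll R^\eps\delta^{-2}$. Then by (\ref{1.4}),
\[
\delta^s\mes\A\le\E_\bp\int_\A|f_{n-2l}(m_\bp^k\alpha)|^s\d\alpha\ll\delta^{-2}R^{\eps-2kl}U_s(n-2l).
\]

On inserting (\ref{1.2}) into either of the last two bounds, we arrive at
\[
\delta^v\mes\A\ll\delta^{t-2}R^{\eps+C-n(k-\Delta-\eta)-lD}.
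\]
Here $\delta^{t-2}\le P^{\tau-t\tau/2}$ and $lD\ge n\tau-D$. The right hand side is therefore $O(R^{\eps+C+D-n(k-\Delta'-\eta)})$, and the sum over $\delta$ is acceptable. This establishes (\ref{5.1}), and with it Theorem \ref{t4}.

\section{The admissible exponents evaluated}
To start the iteration we use known mean values. Let $S_w(P,R)$ be the number of solutions of
\[
x_1^k+\dots+x_w^k=y_1^k+\dots+y_w^k
\]
in positive integers up to $P$ having no prime factor exceeding $R$. The exponent $\lambda_w$ is called \emph{permissible} when, for each $\eps>0$, one has $S_w(P,R)\ll P^{\lambda_w+\eps}$ provided that $\log R/\log P$ is small enough. Since $U_{2w}(n)\ll L^{-2wn}S_w(R^n,R)$, the exponent $\Delta=\lambda_w-2w+k$ is then admissible for $2w$. The finitely many small values of $n$ are absorbed by the constant $C$ in (\ref{1.2}).

By \cite[Appendix]{VW95}, the following exponents, which we have rounded up, are permissible:
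\[
\lambda_8=10.57\ (k=6),\quad\lambda_{10}=13.61\ (k=7),\quad
\lambda_{12}=16.67\ (k=8),\quad\lambda_{13}=17.905\ (k=9).
\]
When $k\ge10$ we use instead \cite[Theorem 2.1]{Woo92}. This shows that $2w-k+\Delta_w$ is permissible, where $\Delta_2=k-2$ and
\[
\Delta_{w+1}=\Delta_w-\frac{2\Delta_w}{k+\Delta_w}\Bigl(1-\Bigl(\frac{k-\Delta_w}{2k}\Bigr)^k\Bigr).
\]

\begin{lemma}\label{l61}
When $6\le k\le16$, the exponent $0$ is admissible for a number $s_0$ with $2k<s_0<H(k)$.
\end{lemma}

\begin{proof}
The results just quoted supply the initial pairs $(s,\Delta)$ in the table below. We apply Theorem \ref{t4} repeatedly with $t=2$, taking $j=1$ when $D>k/9$ and $j=2$ otherwise. Thus
\[
\tau=\frac{3D}{2k+6D}\quad(D>k/9),\qquad\tau=\frac{4D}{2k+14D}\quad(D\le k/9).
\]
The hypotheses of the theorem hold, because $D\le k/3$ throughout and the second case arises only when $k\ge9$. Once $\Delta<\tau$ we have reached the final pair, and one more application with $t=2\Delta/\tau$ gives $s_0$. All entries are rounded up.
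\[
\begin{array}{c|l|l|c}
k&\text{initial pair}&\text{final pair}&s_0\\ \hline
6&(16,\ 0.570)&(20,\ 0.1487)&21.64\\
7&(20,\ 0.610)&(26,\ 0.0466)&26.61\\
8&(24,\ 0.670)&(30,\ 0.1355)&31.82\\
9&(26,\ 0.905)&(36,\ 0.0614)&36.94\\
10&(30,\ 1.020)&(42,\ 0.059)&42.98\\
11&(34,\ 1.044)&(48,\ 0.006)&48.11\\
12&(36,\ 1.263)&(52,\ 0.070)&53.28\\
13&(40,\ 1.285)&(58,\ 0.024)&58.48\\
14&(42,\ 1.505)&(62,\ 0.084)&63.68\\
15&(46,\ 1.525)&(68,\ 0.044)&68.95\\
16&(48,\ 1.747)&(74,\ 0.009)&74.21
\end{array}
\]
When $k=9$, for example, one has $\tau=(\Delta+1)/(2\Delta+8)$, and the successive exponents are $0.905$, $0.7109$, $0.5294$, $0.3606$, $0.2046$ and $0.0614$.
\end{proof}

\section{The minor arc contribution}
From now on $6\le k\le16$. To recover the usual singular series, we attach a short unrestricted factor to each variable. Put $X=R^{n+1}$ and
\[
F(\alpha)=\sum_{m\le P}\omega(m)\sum_{1\le y\le R}e(\alpha m^ky^k)=L^n\sum_{1\le y\le R}f_n(\alpha y^k).
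\]
Each $x\le X$ has $O(1)$ prime factors in $\PP$, so $F(\alpha)=\sum_{x\le X}a_xe(\alpha x^k)$ with $0\le a_x\ll1$. Put $W=R^{1/6}$. Let $\grM$ be the union of the arcs $|\alpha-a/q|\le WX^{-k}$ with $q\le W$ and $(a,q)=1$, and let $\grm=\T\setminus\grM$.

We use the following result of Henriot and Hughes \cite{HH}, which rests on a method of Bourgain \cite{Bou89}. There is a number $\sigma=\sigma(k)>0$ such that, for $u>2k$ and any sum $F=\sum_{x\le X}a_xe(\alpha x^k)$ with bounded coefficients, one has
\begin{equation}\label{7.1}
\int_{|F|\ge X^{1-\sigma}}|F(\alpha)|^u\d\alpha\ll X^{u-k}.
\end{equation}

\begin{lemma}\label{l71}
Let $n$ be large enough in terms of $k$. Then there is a number $\nu>0$ such that, for $v\ge H(k)$ and each fixed integer $c\ne0$, one has
\[
\int_\grm|F(c\alpha)|^v\d\alpha\ll X^{v-k-\nu}.
\]
\end{lemma}

\begin{proof}
Fix $u$ with $s_0<u<H(k)$, and put $\eta=\sigma(u-s_0)/2$. By Minkowski's inequality and Lemma \ref{l61},
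\[
\int_\T|F(\alpha)|^{s_0}\d\alpha\le X^{s_0}U_{s_0}(n)\ll X^{s_0-k}R^{C+k+n\eta}.
\]
When $n\ge(C+k)/\eta$, this is $O(X^{s_0-k+2\eta})$. We use this bound where $|F|<X^{1-\sigma}$, and (\ref{7.1}) elsewhere, to see that $\int_\T|F|^u\ll X^{u-k}$. It therefore suffices to save a positive power of $X$ in $F(c\alpha)$ when $\alpha\in\grm$.

By Dirichlet's theorem there are coprime $a$ and $q$ with $q\le X^kW^{-1/2}$ and $|qc\alpha-a|\le W^{1/2}X^{-k}$. Since $\alpha\in\grm$, we have $q>W^{1/2}$. Put $w=2^{k-1}$. Two applications of H\"older's inequality give
\[
|F(c\alpha)|^{w^2}\ll X^{w^2-w}\Bigl|\sum_{g\le wR^k}\sum_{h\le wP^k}\rho(g)\rho'(h)e(c\alpha gh)\Bigr|,
\]
where $|\rho(g)|$ and $|\rho'(h)|$ are at most the numbers of representations of $g$ and $h$ as sums of $w$ $k$th powers of positive integers up to $R$ and $P$, respectively. Hua's lemma \cite[Lemma 2.5]{Vau97} shows that $\|\rho\|_2\|\rho'\|_2\ll X^{w-k/2+\eps}$. By Cauchy's inequality and \cite[Lemma 2.2]{Vau97}, we conclude that
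\[
|F(c\alpha)|^{w^2}\ll X^{w^2+\eps}\bigl(q^{-1}+R^{-k}+qX^{-k}\bigr)^{1/2}\ll X^{w^2+\eps}W^{-1/4},
\]
as required.
\end{proof}

\section{The major arc contribution}
Fix $n$ as in Lemma \ref{l71}, and let $c_1,\dots,c_s$ be fixed non-zero integers. Write
\[
S(q,a)=\sum_{x=1}^qe(ax^k/q)\quad\text{and}\quad V(\beta;Y)=\int_0^Ye(\beta\xi^k)\d\xi ,
\]
and define
\begin{align*}
\grS(N)&=\sum_{q=1}^\infty\sum_{\substack{a=1\\(a,q)=1}}^qe(-aN/q)\prod_{i=1}^sq^{-1}S(q,c_ia),\\
\grJ(N;\bm)&=\int_{\mathbb R}e(-\beta N)\prod_{i=1}^sV(c_i\beta;m_iR)\d\beta .
\end{align*}

\begin{lemma}\label{l81}
Suppose either that $s\ge2k+1$, or that $s\ge k+2$ and every $c_i$ is $1$. Then uniformly in $N\in\Z$, one has
\[
\int_\grM e(-N\alpha)\prod_{i=1}^sF(c_i\alpha)\d\alpha=\grS(N)\sum_\bm\grJ(N;\bm)\prod_{i=1}^s\frac{\omega(m_i)}{m_i}+O\bigl(X^{s-k}W^{-1/(2k)}\bigr).
\]
\end{lemma}

\begin{proof}
Let $\alpha=a/q+\beta$ lie on one of the arcs of $\grM$. When $\omega(m)\ne0$ we have $(m,q)=1$, whence $S(q,c_iam^k)=S(q,c_ia)$. Sorting $y$ into classes modulo $q$ and summing by parts, we obtain
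\[
F(c_i\alpha)=q^{-1}S(q,c_ia)\sum_m\frac{\omega(m)}mV(c_i\beta;mR)+O(PW^2).
\]
As $\mes\grM\ll W^3X^{-k}$, the error terms contribute $O(X^{s-k}W^{-1})$. We complete the integral using the bound $V(c_i\beta;mR)\ll X(1+X^k|\beta|)^{-1/k}$. The series converges absolutely, and its terms with $q>W$ contribute $O(W^{-1/(2k)})$. This follows from the bound $S(q,c_ia)\ll q^{1-1/k}$ in the first case, and from \cite[Lemma 5.1]{VW18} in the second.
\end{proof}

Here $\sum_m\omega(m)/m\asymp(\log R)^{-n}$. Also, the function $\grJ(\,\cdot\,;\bm)$ is the continuous density of the image of Lebesgue measure on $\prod_i[0,m_iR]$ under the form $\sum c_i\xi_i^k$. It increases with the box, and each box occurring in Lemma \ref{l81} contains $[0,2^{-n}X]^s$.

To prove Theorem \ref{t1}, take every $c_i$ equal to $1$, and choose $R$ so that $N=(2^{-n}X)^k$. Then
\begin{equation}\label{8.1}
\grJ(N';\bm)=\frac{\Gamma(1+1/k)^s}{\Gamma(s/k)}N'^{\,s/k-1}\qquad(0<N'\le N).
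\end{equation}
By \cite[Theorem 4.6]{Vau97}, one has $\grS(N)\gg1$ when $s\ge4k$, and also when $s\ge\frac32k$ and $k$ is not a power of $2$. One of these conditions holds when $s\ge H(k)$. The major arcs therefore contribute $\gg X^{s-k}(\log X)^{-ns}$, and by Lemma \ref{l71} the minor arcs are negligible. Since $F$ has bounded non-negative coefficients, Theorem \ref{t1} follows.

For Theorem \ref{t3}, take $k=9$, $s=37$ and $N=0$. We may suppose that no $c_i$ is zero and, on changing the signs of variables, that $c_1>0>c_2$. Then $\grJ(0;\bm)\gg X^{s-k}$. It is known that a diagonal form of degree $9$ in $37$ variables has a non-trivial zero in every $p$-adic field (see Dodson \cite{Dod}). These zeros are non-singular, and hence $\grS(0)>0$ (see \cite[Chapter 8]{Dav05}). Lemmata \ref{l71} and \ref{l81}, together with H\"older's inequality, now show that the equation has solutions in positive integers when $R$ is large.

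On the other hand, the ninth powers modulo $19$ are $0$ and $\pm1$. Thus $19$ divides $\Phi({\mathbf x})=x_1^9+2x_2^9+4x_3^9+8x_4^9$ only when it divides every $x_i$. By descent, the form $\sum_{i=0}^819^i\Phi({\mathbf x}_i)$ in $36$ variables has no non-trivial integral zero. This completes the proof of Theorem \ref{t3}.

\section{Exceptional sets}
Let $k$ and $s$ be as in Theorem \ref{t2}, so that $s\ge\frac32k\ge k+2$. Take every $c_i$ equal to $1$, and again let $N=(2^{-n}X)^k$. By Lemma \ref{l81} and (\ref{8.1}), the major arcs contribute $\gg X^{s-k}(\log X)^{-ns}$ for each integer $N'$ with $N/2<N'\le N$. If $R_s(N')=0$, then the minor arc contribution has the same absolute value. Suppose that there are $Z$ such integers. Since $2s\ge H(k)$, Bessel's inequality and Lemma \ref{l71} give
\[
ZX^{2s-2k}(\log X)^{-2ns}\ll\int_\grm|F(\alpha)|^{2s}\d\alpha\ll X^{2s-k-\nu}.
\]
Hence $Z\ll N^{1-\nu/(2k)}$, and Theorem \ref{t2} follows by a dyadic summation.

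\end{document}
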